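\documentclass[12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Isolated Diophantine elliptic equilibria]{Isolated Diophantine elliptic equilibria in three degrees of freedom}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every non-zero frequency vector, Diophantine or not, we construct a Gevrey Hamiltonian on $\R^6$ with an elliptic equilibrium of that frequency and no quasi-periodic Lagrangian torus. This was known from four degrees of freedom on, and is impossible in two. When the frequencies have both signs, and also for symplectic maps of $\R^4$, we give explicit examples in which almost every orbit tends to infinity.
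\end{abstract}

\maketitle

\section{Introduction}

Let $\T:=\R/2\pi\Z$. We identify $\R^{2d}$ with $\C^d$ and use the action-angle coordinates given by $z_j=\sqrt{2I_j}\,e^{i\theta_j}$. On $\C^d$, as on $\T^d\times\R^d$, the flow of a Hamiltonian $H$ is defined by $\dot\theta=\partial_IH$, $\dot I=-\partial_\theta H$. A function $f$ then evolves according to
\[
\dot f=\{f,H\}:=\partial_\theta f\cdot\partial_IH-\partial_If\cdot\partial_\theta H .
\]
The origin of $\C^d$ is an \emph{elliptic equilibrium of frequency} $\omega\in\R^d$ if
\begin{equation}\label{ell}
H(z)=\omega\cdot I+O(|z|^3).
\end{equation}
The vector $\omega$ is \emph{Diophantine} if there are $\gamma,\tau>0$ with $|k\cdot\omega|\ge\gamma|k|^{-\tau}$ for all $k\in\Z^d\setminus\{0\}$. By a \emph{quasi-periodic Lagrangian torus} we mean an invariant $C^1$ Lagrangian submanifold on which the flow is topologically conjugate to a linear flow on $\T^d$. No condition is placed on the frequency of this linear flow.

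KAM theory produces such tori near the equilibrium under a non-degeneracy condition on $H$. In two degrees of freedom, Herman's `last geometric theorem' shows that the arithmetic of $\omega$ is enough by itself; see \cite{FK09}, \cite[\S7.1]{EFK} and the introduction of \cite{FS}.

\begin{theorem}[Herman]\label{thm:H}
Let $d=2$ and let $H\in C^\infty$ satisfy \eqref{ell} with $\omega$ Diophantine. Then the quasi-periodic Lagrangian tori contained in any given neighbourhood of the origin fill a set of positive measure.
\end{theorem}

\noindent{\em Remarks}\/:
\begin{enumerate}
\item The same holds for Diophantine elliptic fixed points of smooth area preserving maps of the plane \cite{FK09}. In general, symplectic maps of $\R^{2d-2}$ correspond to flows with $d$ degrees of freedom.
\item Herman \cite{Her} conjectured that the conclusion holds for every $d$ when $H$ is real analytic. For work on that conjecture see \cite{EFK,GvS,Pre}. Here we are concerned only with the smooth and Gevrey categories.
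\end{enumerate}

In \cite[\S3.5]{Her}, Herman announced that Theorem~\ref{thm:H} fails for $d\ge4$, and pointed out that nothing was known for $d=3$. Counterexamples in the parallel setting of an invariant torus were constructed by Eliasson, Fayad and Krikorian \cite{EFK}. Recall that a smooth function is \emph{flat} on a set if it vanishes there with all its derivatives.

\begin{theorem}[Eliasson, Fayad and Krikorian]\label{thm:EFK}
Let $d\ge4$ and $\omega\in\R^d$. There is $H\in C^\infty(\T^d\times\R^d)$ such that $H-\omega\cdot I$ is flat on $\{I_4=0\}$ and every orbit with $I_4\ne0$ is unbounded.
\end{theorem}

Equilibria were treated by Fayad and Saprykina \cite{FS}, whose results read as follows; see also the survey \cite{FK18}.

\begin{theorem}[Fayad and Saprykina]\label{thm:FS}
Let $\omega\in\R^d$.
\begin{enumerate}
\item[(i)] If $d\ge4$, there is a smooth $H$ as in \eqref{ell} with no quasi-periodic Lagrangian torus.
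\item[(ii)] If $d=3$, there is a smooth $H$ as in \eqref{ell} whose quasi-periodic Lagrangian tori lie in countably many hypersurfaces $\{I_3=\mathrm{const}\}$. These hypersurfaces are foliated by invariant tori and accumulate at the origin.
\end{enumerate}
\end{theorem}

Thus a Diophantine equilibrium is always accumulated by Lagrangian tori when $d=2$, and can be isolated from them when $d\ge4$. These results leave one dimension undecided:
\begin{quote}
\emph{Is a Diophantine elliptic equilibrium of a smooth Hamiltonian with three degrees of freedom always accumulated by quasi-periodic Lagrangian tori?}
\end{quote}
We show that the answer is no, and we answer the corresponding question for symplectic maps of $\R^4$. We also extend Theorem~\ref{thm:EFK} to $d=3$ in a neighbourhood of the torus. Before stating the results we describe the regularity of the examples.

\subsection{The class $\cG$}\label{sec:G}

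Let $V$ be an open subset of $\R^a\times\T^b$. We write $\cG(V)$ for the Fr\'echet space of smooth functions $f$ on $V$ such that
\[
\sup_{\alpha}\ \sup_{C}\ \frac{|\partial^\alpha f|}{(\alpha!)^\sigma}<\infty\qquad\text{for every compact $C\subset V$ and every $\sigma>1$}.
\]
This is the intersection of all the Gevrey classes of order $\sigma>1$. The following standard facts are all that we need.

\begin{enumerate}
\item[(G1)] The class $\cG$ contains the real analytic functions and is closed under products, derivatives and composition \cite{Rod}. The flow of a vector field of class $\cG$ is of class $\cG$ \cite{Kom}.
\item[(G2)] There is a non-negative function in $\cG(\R)$ with support in $[0,1]$ and integral $1$. This follows from \cite[Theorem~1.3.5]{Hor}, applied to a multiple of the sequence $(j+2)^{-1}\log^{-2}(j+2)$. In particular, $\cG$ contains cut-off functions.
\item[(G3)] Let $\mathcal B_1,\mathcal B_2,\dots$ be bounded subsets of $\cG(V)$. There are $\delta_n>0$ such that $\sum c_nf_n$ converges in $\cG(V)$ whenever $f_n\in\mathcal B_n$ and $|c_n|\le\delta_n$. Indeed, if $p_1\le p_2\le\cdots$ are seminorms defining the topology, it suffices that $\delta_n\sup_{\mathcal B_n}p_n\le2^{-n}$.
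\end{enumerate}

\subsection{The main theorems}

For $d\ge3$ put $Z:=\{z\in\C^d: z_1z_2z_3=0\}$. The first theorem answers the question above. Its hypothesis can be met for any $\omega\neq0$ by renumbering the coordinates.

\begin{theorem}\label{main isolation}
Let $d\ge3$ and let $\omega\in\R^d$ with $\omega_3\neq0$. There is $H\in\cG(\C^d)$ such that $H-\omega\cdot I$ is flat at the origin, the set $Z$ is invariant, and no forward orbit is contained in a compact subset of $\C^d\setminus Z$. In particular, $H$ has no quasi-periodic Lagrangian torus.
\end{theorem}

Together with Theorem~\ref{thm:H}, this gives the exact range of dimensions.

\begin{corollary}
Let $d\ge2$ and let $\omega\in\R^d$ be Diophantine. There is a smooth Hamiltonian with an elliptic equilibrium of frequency $\omega$ that is not accumulated by quasi-periodic Lagrangian tori if and only if $d\ge3$.
\end{corollary}

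If all the $\omega_j$ have the same sign, conservation of energy keeps the orbits near the origin bounded. When this obstruction is absent, much more can be done. We say that an orbit \emph{escapes} forwards (backwards) if it tends to infinity as time tends to $+\infty$ (to $-\infty$). An invariant open set is called \emph{transient} if every orbit in it escapes in at least one direction and almost every orbit in it escapes in both. A transient set meets no compact invariant set.

\begin{theorem}\label{main escape}
Let $d\ge3$.
\begin{enumerate}
\item[(E)] Let $\omega\in\R^d$ with $\omega_1\omega_3<0$. There is $H\in\cG(\C^d)$ with a complete flow such that $H-\omega\cdot I$ is flat at the origin and $\C^d\setminus Z$ is transient.
\item[(P)] Let $\omega\in\R^{d-1}$. There is a symplectic diffeomorphism of $\C^{d-1}$ of class $\cG$ which is tangent to infinite order at the origin to the rotation $z_j\mapsto e^{2\pi i\omega_j}z_j$, and for which $\{z_1z_2\neq0\}$ is transient.
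\item[(T)] Let $\omega\in\R^d$ with $\omega_3\ne0$. There is $H\in\cG(\T^d\times\R^d)$ with a complete flow such that $H-\omega\cdot I$ is flat on $\{I_1\ge-1,\ I_2=0\}$ and $\{I_1>-1,\ I_2\neq0\}$ is transient.
\end{enumerate}
In cases {\rm(E)} and {\rm(P)} there is no compact invariant $C^1$ Lagrangian submanifold, whatever the dynamics on it.
\end{theorem}

\noindent{\em Remarks}\/:
\begin{enumerate}
\item For $d\ge4$, the $C^\infty$ form of Theorem~\ref{main isolation} is in essence Theorem~\ref{thm:FS}(i); the new case is $d=3$. As far as we know, transience near a Diophantine equilibrium is new for every $d$. The flows of \cite{FS} are rigid, so their orbits are recurrent, and the unbounded orbits of \cite{EFK} oscillate. The earlier unstable examples of Douady \cite{Dou} do not exclude invariant tori.

\item Our results have two limitations. When the $\omega_j$ all have the same sign, we exclude the invariant Lagrangian tori that avoid $Z$ or are unions of minimal sets, but not arbitrary ones. In case (T), the torus $\T^d\times\{0\}$ is still accumulated by the tori in $\{I_2=0\}$, just as in Theorem~\ref{thm:EFK}.

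\item The idea of moving the frequency vector along a flat path of non-Diophantine vectors comes from \cite{EFK}, where a fourth action parametrises the path. For $d=3$ no action is spare. The natural substitute
\[
A(I_3)I_1+B(I_3)I_2+C(I_3)
\]
has bordered Hessian determinant $(AB'-A'B)^2$. It is therefore isoenergetically non-degenerate wherever the ratio $A:B$ moves, and there its KAM tori survive all small perturbations. The arXiv version of \cite{FS} starts from a Hamiltonian of this form, and for this reason we have not been able to follow its density argument for $d=3$ when $\omega$ is Diophantine. Nothing below depends on Theorem~\ref{thm:FS}, so our theorems also answer Herman's question for $d=3$ independently of it.

\item We use instead an integrable Hamiltonian whose energy surfaces are made of planar and cylindrical pieces, the direction of the cylinders changing from one piece to the next. Drift along a resonant line lying in an energy surface is a classical mechanism \cite{Nek}, as is the instability caused by a single resonant monomial \cite{Che}. The point here is to let infinitely many such resonances overlap while keeping one strict Lyapunov function. Theorem~\ref{main isolation} also uses the conjugation method of Anosov and Katok \cite{AK} in the Baire category form of Fathi and Herman \cite{FH}. Removing tori by driving orbits towards the coordinate hyperplanes is the strategy of \cite{FS}.
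\end{enumerate}

\section{Preliminary reductions}\label{sec:red}

We first dispose of the final assertion in each theorem. The set $Z$ contains no $C^1$ Lagrangian submanifold. Otherwise, by Baire's theorem, an open piece of it would lie in a hyperplane $\{z_j=0\}$. This is a symplectic space of dimension $2d-2$, so it has no isotropic subspace of dimension $d$. The same applies to $\{z_1z_2=0\}\subset\C^{d-1}$, and the final assertion of Theorem~\ref{main escape} follows from the rest. In Theorem~\ref{main isolation}, every compact minimal set meets the closed invariant set $Z$ and is therefore contained in it. A quasi-periodic torus is a union of compact minimal sets, so it lies in $Z$ and is not Lagrangian.

It is enough to treat $d=3$, since we may add $\sum_{j\ge4}\omega_jI_j$ to the Hamiltonian or, in case (P), take a product with a rotation. After dividing by $\omega_3$ we may assume that
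\[
\omega=(\omega_1,\omega_2,1).
\]
This may reverse time, which is harmless. Theorem~\ref{main escape} is symmetric in time, and a compact set contains a half-orbit only if it contains a full orbit. In case (P) we simply append $\omega_3=1$ to the given vector.

We shall work in three phase spaces $M$, each with an open subset $M^\circ$ and a function $x$:
\[
\begin{array}{llll}
\text{(E)}& M=\C^3, & M^\circ=\{z_1z_2z_3\ne0\}, & x=I_1;\\[.5ex]
\text{(P)}& M=\C^2\times\T\times\R,\quad & M^\circ=\{z_1z_2\ne0\}, & x=I_1;\\[.5ex]
\text{(T)}& M=\T^3\times\R^3, & M^\circ=\{I_1>-1,\ I_2>0\},\quad & x=I_1+1.
\end{array}
\]
In (P) the last two coordinates are $(\theta_3,I_3)$. In all cases we set $y:=I_2$, so that $x,y>0$ on $M^\circ$. Theorem~\ref{main isolation} is proved in the phase space (E), with no assumption on the sign of $\omega_1$.

By (G2) there is a non-decreasing $\chi\in\cG(\R)$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $n\ge1$ let
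\[
a_n:=4^{-n},\qquad \chi_n(t):=\chi(t/a_n-1),\qquad g_n(t):=\int_{-\infty}^t\chi_n .
\]
Thus $\chi_n(t)=g_n(t)=0$ for $t\le a_n$, and $\chi_n(t)=1$ for $t\ge2a_n$. We also fix $\varphi\in\cG(\R)$ with
\begin{equation}\label{phi}
0\le\varphi\le1,\qquad \varphi=0\ \text{ on }(-\infty,0],\qquad \varphi'>0\ \text{ on }(0,\infty).
\end{equation}
To obtain it, sum the functions $\chi((t-p)/(q-p))$ over all rational $0<p<q$, with positive coefficients that are small enough for (G3) and have sum at most $1$.

By (G1), the set $\{g_n(y-\ep x):0\le\ep\le1\}$ is bounded in $\cG(M)$ for each $n$. Let $\delta_n\in(0,2^{-n}]$ be numbers given by (G3) for these sets. If $\omega_1<0$, we also require that
\begin{equation}\label{delta1}
\delta_1(|\omega_2|+1)<|\omega_1| .
\end{equation}

\section{The division of the action space}\label{sec:div}

A sequence $(v_n)_{n\ge1}$ in $\Q^2$ is an \emph{admissible polygon} if it converges to $(\omega_1,\omega_2)$ and, for all $n\geq 1$,
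\begin{equation}\label{adm}
v_n-v_{n+1}=\beta_n(-\ep_n,1)\quad\text{with}\quad 0<\beta_n<\delta_n,\quad 0<\ep_{n+1}<\ep_n<\delta_n .
\end{equation}
The numbers $\beta_n$ and $\ep_n$ are then rational, and $\ep_n\to0$.

\begin{lemma}
Admissible polygons exist.
\end{lemma}

\begin{proof}
Take a strictly decreasing sequence with $0<t_n<\delta_n/2$. The points $(\omega_1-t_n^2,\ \omega_2+t_n)$ satisfy \eqref{adm} with $\beta_n=t_n-t_{n+1}$ and $\ep_n=t_n+t_{n+1}$. The inequalities in \eqref{adm} are strict, each involves finitely many points, and each point occurs in finitely many of them. We may therefore move the points into $\Q^2$ one at a time, the $n$th by less than $1/n$, while preserving all the inequalities.
\end{proof}

Fix an admissible polygon and put $\ell_n(x,y):=y-\ep_nx$. On the half-plane $\Pi:=\{(x,y):x\ge0\}$ we have
\begin{equation}\label{order}
\ell_1\le\ell_2\le\ell_3\le\dots\le y .
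\end{equation}
Define relatively open subsets of $\Pi$ by
\[
U_1:=\{\ell_2>2a_2\},\qquad U_n:=\{\ell_{n+1}>2a_{n+1},\ \ \ell_{n-1}<a_{n-1}\}\quad(n\ge2).
\]
The strips $\{a_n\le\ell_n\le2a_n\}$ fan out as $x$ grows, and $U_n$ consists of the $n$th strip together with the gaps on either side of it.

\begin{lemma}\label{lem:U}
The sets $U_n$ have the following properties.
\begin{enumerate}
\item[(i)] Their union is $\Pi\cap\{y>0\}$.
\item[(ii)] On $U_n$ we have $\ell_m>2a_m$ for $m>n$, and $\ell_m<a_m$ for $m<n$.
\item[(iii)] $U_n\cap U_m=\emptyset$ if $|n-m|\ge2$. A point of $U_n$ lies in $U_{n+1}$ if and only if $\ell_n<a_n$. For $n\ge2$, it lies in $U_{n-1}$ if and only if $\ell_n>2a_n$.
\item[(iv)] If $p\in U_n$ and $t\ge0$, then $p$ and $p+t(1,\ep_n)$ belong to exactly the same sets $U_m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{order}, $y>0$ on each $U_n$. Conversely, if $y>0$ then $\ell_{n+1}>2a_{n+1}$ for large $n$, because $\ep_n\to0$. Take the least such $n\geq 1$. If $n\ge2$ then $\ell_{n-1}\le\ell_n\le2a_n<a_{n-1}$. In either case the point lies in $U_n$.

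(ii) This is immediate from \eqref{order}, since $(a_n)$ decreases.

(iii) If $m\ge n+2$, then (ii) gives $\ell_{n+1}>2a_{n+1}$ on $U_n$ and $\ell_{n+1}<a_{n+1}$ on $U_m$. Among the inequalities defining $U_{n\pm1}$, those that do not involve $\ell_n$ hold throughout $U_n$, again by (ii).

(iv) In the direction $(1,\ep_n)$ the function $\ell_{n+1}$ increases, $\ell_{n-1}$ decreases and $\ell_n$ is constant. So the point stays in $U_n$, and (iii) applies.
\end{proof}

\section{A resonant integrable Hamiltonian}\label{sec:N}

To an admissible polygon we attach the function
\begin{equation}\label{N}
N:=\omega\cdot I+\sum_{n\ge1}\beta_n\,g_n(\ell_n(x,y)).
\end{equation}
The series converges in $\cG(M)$ by the choice of $\delta_n$. For each $n$, let $k_n\in(2\Z)^3$ be a positive multiple of the rational vector
\[
\big(1,\ \ep_n,\ -v_n\cdot(1,\ep_n)\big).
\]
From now on $\nabla$ denotes the gradient with respect to $I\in\R^3$. We say that a point of $M^\circ$, or its action $I$, lies in $U_n$ if $(x,y)$ does. Note that
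\begin{equation}\label{kl}
k_n\cdot\nabla\ell_m=k_{n,1}(\ep_n-\ep_m).
\end{equation}

\begin{proposition}\label{prop:N}
On $U_n$ we have $k_n\cdot\nabla N=0$. Moreover $k_{n,1},k_{n,2}\ge2$, and $k_{n,3}\ge2$ if $\omega_1<0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:U}(ii), on $U_n$ we have $\chi_m(\ell_m)=1$ for $m>n$ and $\chi_m(\ell_m)=0$ for $m<n$. Differentiating \eqref{N} and summing the telescoping series from \eqref{adm}, we find that
\[
\nabla N=\big(v_{n+1}+\chi_n(\ell_n)(v_n-v_{n+1}),\ 1\big)\qquad\text{on }U_n .
\]
This vector is orthogonal to $k_n$, because $(1,\ep_n)$ is orthogonal to $v_n-v_{n+1}$. The entries $k_{n,1}$ and $k_{n,2}$ are positive and even. Finally,
\[
v_n\cdot(1,\ep_n)=\omega_1+\ep_n\omega_2+\sum_{m>n}\beta_m(\ep_n-\ep_m)\le\omega_1+\ep_n(|\omega_2|+1),
\]
which is negative by \eqref{delta1} if $\omega_1<0$.
\end{proof}

So every invariant torus of $N$ in $M^\circ$ is resonant, although $\omega$ may be Diophantine. It remains to destroy these tori.

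\section{An escape principle}

The following form of the Lyapunov function argument will give Theorem~\ref{main escape}.

\begin{proposition}\label{prop:escape}
Consider a complete smooth flow on a manifold $X$ with an invariant open set $X^\circ$. Let $K$ and $L$ be smooth real functions on $X$ which vanish outside $X^\circ$. Suppose that the following hold on $X^\circ$.
\begin{enumerate}
\item \textbf{Conservation property}: $\dot K=0$.
\item \textbf{Monotonicity property}: $\dot L>0$.
\end{enumerate}
Then the orbit of each $p\in X^\circ$ escapes in at least one direction. It escapes in both directions if $K(p)\neq0$.
\end{proposition}

\begin{proof}
Suppose that the orbit of $p$ does not escape forwards, so that it has a forward limit point $q$. Since $L$ increases along the orbit, it converges to $L(q)$. Hence $L$ is constant on the forward limit set, which contains the orbit of $q$. By the monotonicity property, $q\notin X^\circ$. Therefore
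\[
K(p)=K(q)=0\qquad\text{and}\qquad L(p)<L(q)=0 .
\]
In the same way, if the orbit does not escape backwards then $K(p)=0$ and $L(p)>0$. Both assertions follow.
\end{proof}

\section{Proof of Theorem \ref{main escape} from Proposition \ref{prop:escape}}\label{sec:proof}

With $\varphi$ as in \eqref{phi}, define functions $\zeta_n:\R^2\to[0,1]$ by $\zeta_1:=\varphi(\ell_2-2a_2)$ and, for $n\ge2$,
\begin{equation}\label{zeta}
\zeta_n:=\big(1-\chi_n(\ell_n)\big)\,\varphi(\ell_{n+1}-2a_{n+1})+\chi_n(\ell_n)\,\varphi(a_{n-1}-\ell_{n-1}).
\end{equation}
Next, define $w_j=\mu_j(I_j)e^{i\theta_j}$ for $j=1,2,3$ as follows.
\begin{itemize}
\item If the $j$th factor of $M$ is $\C$, then $w_j:=z_j/\sqrt{1+|z_j|^2}$.
\item In case (T), $w_1:=\varphi(I_1+1)e^{i\theta_1}$.
\item In all remaining cases, $w_j:=e^{i\theta_j}$.
\end{itemize}
Each $w_j$ is of class $\cG$ and has modulus at most $1$. On $M^\circ$ we have $\mu_j>0$ and $\mu_j'\ge0$.

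Write $w^{k}:=w_1^{k_1}w_2^{k_2}w_3^{k_3}$. In case (E) our hypothesis is that $\omega_1<0$. Hence, by Proposition~\ref{prop:N}, the exponent $k_{n,j}$ is at least $2$ unless $w_j=e^{i\theta_j}$. So $w^{k_n}$ is of class $\cG$ and $|w^{k_n}|\le1$. By (G3) we may choose $c_n>0$ such that $\sum c_n|k_n|\le1$ and the series
\begin{equation}\label{F}
F:=\sum_{n\ge1}c_n\,\zeta_n(x,y)\,w^{k_n}
\end{equation}
converges in $\cG(M)$. We set
\[
K:=\operatorname{Re}F,\qquad L:=\operatorname{Im}F,\qquad H:=N+K .
\]
Three things have to be checked.

\begin{enumerate}
\item[Step 1:] The flow of $H$ is complete, $M^\circ$ is invariant, and $F$ vanishes outside $M^\circ$. Also, $H-\omega\cdot I$ is flat on $\{x\ge0,\ y\le0\}$. See \S\ref{sec:cut}.
\item[Step 2:] The conservation property holds on $M^\circ$. See \S\ref{sec:cons}.
\item[Step 3:] The monotonicity property holds on $M^\circ$. See \S\ref{sec:mono}.
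\end{enumerate}

Assuming these steps, we finish the proof. Fix the action $I$ of a point of $M^\circ$. By Lemma~\ref{lem:U} and Lemma~\ref{lem:zeta} below, one or two of the terms in \eqref{F} are non-zero at $I$. So $K$ is a trigonometric polynomial in $\theta$, and it is positive at $\theta=0$. By Fubini's theorem, $K\ne0$ almost everywhere on $M^\circ$, and also almost everywhere on $M^\circ\cap\{\theta_3=0\}$.

\emph{Case} (E). Apply Proposition~\ref{prop:escape} with $X=M$ and $X^\circ=M^\circ$.

\emph{Case} (P). The functions $H-I_3$ and $F$ do not depend on $I_3$. The flow therefore descends to $X=\C^2\times\T$, with $\dot\theta_3=1$, and Proposition~\ref{prop:escape} applies there. The return map $f$ to $\{\theta_3=0\}$ is the time $2\pi$ map of the time-periodic Hamiltonian $H-I_3$ on $\C^2$. It is symplectic, it is of class $\cG$ by (G1), and $\{z_1z_2\ne0\}$ is transient for it. The Hamiltonian $H-I_3$ differs from $\omega_1I_1+\omega_2I_2$ by a function that is flat at $z=0$. Hence $f$ has the same Taylor series at the origin as the rotation.

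\emph{Case} (T). Proposition~\ref{prop:escape} shows that $\{I_1>-1,\ I_2>0\}$ is transient for $H$. Write $H=\omega\cdot I+R^+$, and let $R^-$ be the corresponding function for the frequency $(\omega_1,-\omega_2,1)$. Let $S$ be the symplectic involution that changes the signs of $\theta_2$ and $I_2$, and consider
\[
\widetilde H:=\omega\cdot I+R^++R^-\circ S .
\]
By Step 1, $\widetilde H=H$ on $\{I_1>-1,\ I_2>0\}$. On $\{I_1>-1,\ I_2<0\}$, the flow of $\widetilde H$ is conjugate by $S$ to the flow built for $(\omega_1,-\omega_2,1)$. On $\{I_1\le-1\}$ the function $\widetilde H$ depends only on $I$, and on $\{I_1\ge-1,\ I_2=0\}$ the difference $\widetilde H-\omega\cdot I$ is flat. So $\widetilde H$ has the required properties.

\section{The cut-off functions and completeness of the flow}\label{sec:cut}

The functions $\zeta_n$ are designed so that each one grows in its own resonant direction and, where two of them overlap, is constant in the direction of the other.

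\begin{lemma}\label{lem:zeta}
Let $n\ge1$.
\begin{enumerate}
\item[(i)] On $\Pi\setminus U_n$ we have $\zeta_n=0$ and $\nabla\zeta_n=0$.
\item[(ii)] On $U_n$ we have $\zeta_n>0$ and $k_n\cdot\nabla\zeta_n>0$.
\item[(iii)] On $U_n$ we have $k_n\cdot\nabla\zeta_m=0$ for every $m\neq n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is clear for $n=1$, so let $n\ge2$. If $\ell_{n+1}\le2a_{n+1}$, then $\ell_n<a_n$ by \eqref{order}, so $\chi_n(\ell_n)=0$ and both terms of \eqref{zeta} vanish. If $\ell_{n-1}\ge a_{n-1}$, then $\ell_n>2a_n$, so $\chi_n(\ell_n)=1$ and again both terms vanish. Since $\zeta_n\ge0$ on $\R^2$, its gradient vanishes wherever $\zeta_n$ does.

(ii) On $U_n$ the arguments of $\varphi$ in the definition of $\zeta_n$ are positive. By \eqref{kl} they have positive derivative in the direction $k_n$, whereas $\ell_n$ is constant in that direction. Now use \eqref{phi}.

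(iii) By (i) it suffices to consider points of $U_n\cap U_m$, so that $m=n\pm1$. By Lemma~\ref{lem:U}(ii), on $U_n$ we have $\chi_{n+1}(\ell_{n+1})=1$ and, if $n\ge2$, $\chi_{n-1}(\ell_{n-1})=0$. Hence on $U_n$
\[
\zeta_{n+1}=\varphi(a_n-\ell_n)\qquad\text{and}\qquad\zeta_{n-1}=\varphi(\ell_n-2a_n).
\]
Both are functions of $\ell_n$ alone, and $k_n\cdot\nabla\ell_n=0$.
\end{proof}

We can now carry out Step 1. By \eqref{order} and Lemma~\ref{lem:zeta}(i), the $n$th terms of the series in \eqref{N} and \eqref{F} vanish on $\{x\ge0,\ y<2a_{n+1}\}$. Both series converge in $C^\infty$, so $H-\omega\cdot I$ is flat on $\{x\ge0,\ y\le0\}$. In cases (E) and (P) this set is $\{z_2=0\}$.

Next, each term of \eqref{F} vanishes together with its differential on $M\setminus M^\circ$. In cases (E) and (P) this is because it contains a factor $w_j^2$ for each complex coordinate $z_j$. In case (T) it follows from the factor $\varphi(x)$ when $x\le0$, and from the previous paragraph when $x>0$ and $y\le0$. So on $M\setminus M^\circ$ we have $F=0$, and the vector field of $H$ is that of $N$. As the flow of $N$ preserves the actions, $M\setminus M^\circ$ is invariant. Hence so is $M^\circ$.

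Finally, on $M^\circ$ we have $|\dot I|=|\partial_\theta K|\le\sum c_n|k_n|\le1$. The map $I:M\to\R^3$ is proper, so the flow is complete.

\section{Verification of the conservation property}\label{sec:cons}

On $M^\circ$ write
\[
F=\sum_n\rho_n(I)\,e^{i\psi_n},\qquad \psi_n:=k_n\cdot\theta,\qquad \rho_n:=c_n\,\zeta_n\,\mu^{k_n},
\]
where $\mu^{k_n}:=\prod_j\mu_j(I_j)^{k_{n,j}}$. The sum is locally finite. Since $N$ depends only on $I$,
\begin{equation}\label{FN}
\{F,N\}=i\sum_n\rho_n\,e^{i\psi_n}\,(k_n\cdot\nabla N)=0 .
\end{equation}
Indeed, $k_n\cdot\nabla N=0$ on $U_n$ by Proposition~\ref{prop:N}, and $\rho_n=0$ outside $U_n$ by Lemma~\ref{lem:zeta}(i). Taking real parts gives $\dot K=\{K,N\}+\{K,K\}=0$.

\section{Verification of the monotonicity property}\label{sec:mono}

The imaginary part of \eqref{FN} shows that $\dot L=\{L,K\}$. We have
\begin{align*}
\partial_\theta L&=\sum_n\rho_n\cos\psi_n\;k_n, & \partial_IK&=\sum_m\cos\psi_m\,\nabla\rho_m,\\
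\partial_\theta K&=-\sum_n\rho_n\sin\psi_n\;k_n, & \partial_IL&=\sum_m\sin\psi_m\,\nabla\rho_m,
\end{align*}
and therefore
\begin{equation}\label{LK}
\dot L=\sum_{n,m}\rho_n\,(k_n\cdot\nabla\rho_m)\cos(\psi_n-\psi_m).
\end{equation}
By the product rule,
\[
k_n\cdot\nabla\rho_m=c_m\,\mu^{k_m}\,(k_n\cdot\nabla\zeta_m)+\rho_m\sum_{j=1}^3\frac{\mu_j'}{\mu_j}\,k_{n,j}\,k_{m,j}.
\]
By Lemma~\ref{lem:zeta}(i) and (iii), $\rho_n\,(k_n\cdot\nabla\zeta_m)=0$ whenever $m\neq n$. Substituting into \eqref{LK}, we obtain
\[
\dot L=\sum_nc_n^2\,\mu^{2k_n}\,\zeta_n\,(k_n\cdot\nabla\zeta_n)\;+\;\sum_{j=1}^3\frac{\mu_j'}{\mu_j}\,\Big|\sum_nk_{n,j}\,\rho_n\,e^{i\psi_n}\Big|^2 .
\]
All the terms on the right are non-negative. Every point of $M^\circ$ lies in some $U_n$ by Lemma~\ref{lem:U}(i), and there the $n$th term of the first sum is positive by Lemma~\ref{lem:zeta}(ii). Hence $\dot L>0$ on $M^\circ$, and Theorem~\ref{main escape} is proved. \qed

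\section{Arbitrary frequencies: proof of Theorem \ref{main isolation}}\label{sec:iso}

Here $M=\C^3$ and $M^\circ=\C^3\setminus Z\cong\T^3\times O$, where $O:=(0,\infty)^3$. If the frequencies all have the same sign, Poincar\'e recurrence rules out a strict Lyapunov function, so we argue by category.

Let $\cN$ be the set of Hamiltonians \eqref{N} attached to admissible polygons. Let $\cD$ be the group of symplectic diffeomorphisms of $\C^3$ which are of class $\cG$ together with their inverses, and which equal the identity outside a compact subset of $M^\circ$. Put
\[
\cX:=\text{the closure in $\cG(\C^3)$ of }\ \{N\circ\Phi:\ N\in\cN,\ \Phi\in\cD\}.
\]
This is a non-empty, completely metrisable space.

Each $N\circ\Phi$ agrees with $N$ near $Z$. So its difference with $\omega\cdot I$ is flat at the origin, and its vector field is tangent to each hyperplane $\{z_j=0\}$. These conditions are closed, and hence they hold for every $H\in\cX$.

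For a compact set $C\subset M^\circ$, let $\cO(C)$ be the set of $H\in\cX$ having no forward orbit contained in $C$. If $H\in\cO(C)$, then each point of $C$ is carried outside $C$ in finite time. This persists for nearby points and nearby Hamiltonians, so $\cO(C)$ is open by the compactness of $C$. Its density will follow from the next statement.

\begin{proposition}\label{prop:push}
Let $N\in\cN$ and let $C\subset M^\circ$ be compact. There are $\Psi\in\cD$ with $N\circ\Psi=N$, and an integer $m\geq1$, such that for every $s>0$ the Hamiltonian
\[
N_s:=N+s\,g_m(\ell_m)+\sqrt2\,s\,g_{m+1}(\ell_{m+1})
\]
has no forward orbit contained in $\Psi^{-1}(C)$.
\end{proposition}

\begin{proof}
We use the notation attached to the polygon of $N$, regard the $U_n$ as open subsets of $O$, and write $\psi_n=k_n\cdot\theta$.

\emph{Construction of $\Psi$.} Choose a compact box $B\subset O$ with $C\subset\T^3\times B$. By Lemma~\ref{lem:U}(i) we can write $B=A_1\cup\dots\cup A_r$ with compact, possibly empty, sets $A_n\subset U_n$. By Lemma~\ref{lem:U}(iv), the compact set
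\[
A_n':=\{I+tk_n:\ I\in A_n,\ t\ge0\}\cap B
\]
is also contained in $U_n$. Choose a non-negative $\eta_n\in\cG(O)$ with compact support in $U_n$ such that
\begin{equation}\label{eta}
|k_n|\,\eta_n>\operatorname{diam}B\qquad\text{on }A_n' .
\end{equation}
Choose $u\in\cG(\T)$ supported in $[-1,1]$, with $u(0)=0$ and $u'(0)=1$. Let $\Psi$ be the time one map of
\[
G:=-\sum_{n=1}^r\eta_n(I)\,u(\psi_n).
\]
This function has compact support in $M^\circ$, so $\Psi\in\cD$. Proposition~\ref{prop:N} gives $\{N,G\}=0$, and so $N\circ\Psi=N$. The equations of motion of $G$ are
\begin{equation}\label{Gflow}
\dot\theta=-\sum_{n=1}^ru(\psi_n)\nabla\eta_n(I),\qquad \dot I=\sum_{n=1}^r\eta_n(I)\,u'(\psi_n)\,k_n .
\end{equation}
Only the indices in $J(I):=\{n\le r: I\in U_n\}$ contribute to these sums. By Lemma~\ref{lem:U}(iii), there are at most two of them.

\emph{The motion of the phases.} Take $m:=r+1$. Orbits in $Z$ do not meet $\Psi^{-1}(C)$, so consider a forward orbit $\Gamma$ of $N_s$ in $M^\circ$. Its action $I$ is constant. If $n\in J(I)$, then $\chi_m(\ell_m)=\chi_{m+1}(\ell_{m+1})=1$ at $I$ by Lemma~\ref{lem:U}(ii). Thus, by Proposition~\ref{prop:N} and \eqref{kl}, along $\Gamma$ we have
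\[
\dot\psi_n=k_n\cdot\nabla N_s=s\,k_{n,1}\big[(\ep_n-\ep_m)+\sqrt2\,(\ep_n-\ep_{m+1})\big]>0 .
\]
If $J(I)$ has two elements $n\ne n'$, then the two speeds are rationally independent. This is because the $\ep_j$ are rational and
\[
\det\begin{pmatrix}\ep_n-\ep_m&\ep_n-\ep_{m+1}\\ \ep_{n'}-\ep_m&\ep_{n'}-\ep_{m+1}\end{pmatrix}=(\ep_n-\ep_{n'})(\ep_m-\ep_{m+1})\neq0 .
\]
In that case $\psi_{n'}$ takes a dense set of values at the successive times when $\psi_n$ takes any prescribed value. We now find a point $p\in\Gamma$ with $\Psi(p)\notin C$.

\emph{The case $I\notin B$.} There is $p\in\Gamma$ at which $\psi_n\notin\supp u$ for every $n\in J(I)$. By \eqref{Gflow}, $\Psi(p)=p$, and $p\notin C$.

\emph{The case $I\in B$.} Pick $n$ with $I\in A_n$. There is $p=(\theta,I)\in\Gamma$ at which $\psi_n=0$, and at which $\psi_{n'}\notin\supp u$ for the other element $n'$ of $J(I)$, if there is one. Let $\lambda$ be the solution of
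\[
\dot\lambda=\eta_n(I+\lambda k_n),\qquad\lambda(0)=0 .
\]
It is non-decreasing, and $I+\lambda(t)k_n$ stays in $\supp\eta_n$. By Lemma~\ref{lem:U}(iv), $J(I+\lambda(t)k_n)=J(I)$ for all $t\ge0$. It follows that the curve $t\mapsto(\theta,\ I+\lambda(t)k_n)$ solves \eqref{Gflow}. Hence
\[
\Psi(p)=(\theta,\ I+\lambda(1)k_n).
\]
Suppose that $I+\lambda(1)k_n\in B$. Since $B$ is convex, we then have $I+\lambda(t)k_n\in A_n'$ for $0\le t\le1$. Now \eqref{eta} gives $\lambda(1)|k_n|>\operatorname{diam}B$, which is absurd. So $\Psi(p)\notin C$.
\end{proof}

We deduce that $\cO(C)$ is dense in $\cX$. Let $N\in\cN$ and $\Phi\in\cD$. Apply Proposition~\ref{prop:push} to $N$ and $\Phi(C)$, and set
\[
H_s:=N_s\circ\Psi^{-1}\circ\Phi .
\]
This depends affinely on $s$, and $H_0=N\circ\Phi$. So $H_s\to N\circ\Phi$ in $\cG(\C^3)$ as $s\to0$.

Let $s_1,s_2>0$ be small rationals. Replacing $\beta_m$ by $\beta_m+s_1$ and $\beta_{m+1}$ by $\beta_{m+1}+s_2$ moves finitely many vertices of the polygon by rational vectors, and it preserves \eqref{adm}. Hence
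\[
N+s_1g_m(\ell_m)+s_2g_{m+1}(\ell_{m+1})\in\cN .
\]
Composing with $\Psi^{-1}\circ\Phi$ and letting $(s_1,s_2)\to(s,\sqrt2\,s)$, we see that $H_s\in\cX$ for all small $s>0$.

The map $\Psi^{-1}\circ\Phi$ carries orbits of $H_s$ to orbits of $N_s$, and it carries $C$ to $\Psi^{-1}(\Phi(C))$. Thus $H_s\in\cO(C)$, which proves density.

Finally, let $C_j:=\T^3\times[1/j,j]^3$. Every compact subset of $M^\circ$ lies in some $C_j$, and by Baire's theorem $\bigcap_j\cO(C_j)$ is non-empty. Any $H$ in this intersection satisfies Theorem~\ref{main isolation}. \qed

\begin{thebibliography}{99}

\bibitem{AK} D.~V.~Anosov and A.~B.~Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. \textbf{23} (1970), 1--35.

\bibitem{Che} T.~M.~Cherry, \emph{On periodic solutions of Hamiltonian systems of differential equations}, Phil. Trans. Roy. Soc. London Ser. A \textbf{227} (1928), 137--221.

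\bibitem{Dou} R.~Douady, \emph{Stabilit\'e ou instabilit\'e des points fixes elliptiques}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{21} (1988), 1--46.

\bibitem{EFK} L.~H.~Eliasson, B.~Fayad and R.~Krikorian, \emph{Around the stability of KAM tori}, Duke Math. J. \textbf{164} (2015), 1733--1775; arXiv:1311.7334.

\bibitem{FH} A.~Fathi and M.~R.~Herman, \emph{Existence de diff\'eomorphismes minimaux}, Ast\'erisque \textbf{49} (1977), 37--59.

\bibitem{FK09} B.~Fayad and R.~Krikorian, \emph{Herman's last geometric theorem}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{42} (2009), 193--219.

\bibitem{FK18} B.~Fayad and R.~Krikorian, \emph{Some questions around quasi-periodic dynamics}, arXiv:1809.10375.

\bibitem{FS} B.~Fayad and M.~Saprykina, \emph{Isolated elliptic fixed points for smooth Hamiltonians}, arXiv:1602.02659.

\bibitem{GvS} M.~Garay and D.~van Straten, \emph{The Herman invariant tori conjecture}, arXiv:1909.06053.

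\bibitem{Her} M.~R.~Herman, \emph{Some open problems in dynamical systems}, Doc. Math., Extra Vol. ICM II (1998), 797--808.

\bibitem{Hor} L.~H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.

\bibitem{Kom} H.~Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A \textbf{56} (1980), 137--142.

\bibitem{Nek} N.~N.~Nekhoroshev, \emph{An exponential estimate of the time of stability of nearly integrable Hamiltonian systems}, Russian Math. Surveys \textbf{32} (1977), no.~6, 1--65.

\bibitem{Rod} L.~Rodino, \emph{Linear partial differential operators in Gevrey spaces}, World Scientific, 1993.

\bibitem{Pre} \emph{Invariant Lagrangian tori near a Diophantine elliptic fixed point}, preprint, arXiv:2612.40898.

\end{thebibliography}

\end{document}
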